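\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\newcommand{\ab}{{\rm ab}}
\newcommand{\bfsig}{{\boldsymbol{\sigma}}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\lie}{\mathfrak{l}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Anabelian geometry over random algebraic extensions}
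\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Grothendieck's anabelian conjecture, for hyperbolic curves and for function fields, over the fixed field of two or more random Galois automorphisms of a finitely generated extension of $\QQ$. The main step shows that over any field of characteristic zero, Tate's conjecture on homomorphisms to abelian varieties implies Grothendieck's conjecture.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Grothendieck conjectured in \cite{Grothendieck} that hyperbolic curves and function fields over a finitely generated extension $M$ of $\QQ$ can be read off from their fundamental groups. After work of Nakamura, Pop and Tamagawa, cf.~\cite{NTM}, Mochizuki \cite[Theorems A and B]{Mochizuki} proved this in the following strong form.
\begin{enumerate}
\item[(G1)] For every smooth variety $X$ and every hyperbolic curve $Y$ over $M$, the natural map
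\[
\Hom_M^{\rm dom}(X,Y)\to\Hom^{\rm open}_{\Gal(M)}(\pi_1(X),\pi_1(Y))/\pi_1(Y_{\bar M})
\]
is bijective.
\item[(G2)] For all finitely generated regular extensions $E$ and $F$ of $M$, the natural map
\[
\Hom_M(F,E)\to\Hom^{\rm open}_{\Gal(M)}(\Gal(E),\Gal(F))/\Gal(F\bar M)
\]
is bijective.
\end{enumerate}
Here $\Gal(M)=\Gal(\bar M/M)$, varieties are geometrically integral, and $\Hom^{\rm dom}$ is the set of dominant morphisms. On the right stand the continuous open homomorphisms over $\Gal(M)$, up to conjugation. All fields below, apart from finite fields, have characteristic zero. We say that {\bf Grothendieck's conjecture holds over} a field $M$ if (G1) and (G2) do.

Let $K$ be finitely generated over $\QQ$. For $\bfsig=(\sigma_1,\dots,\sigma_e)\in\Gal(K)^e$, let $\bar K(\bfsig)$ be the fixed field of the closed subgroup $\langle\bfsig\rangle$ generated by the $\sigma_i$. A recurring question of field arithmetic is which of the great theorems about $K$ remain true in $\bar K(\bfsig)$ and its subfields, for almost all $\bfsig$ in the sense of the Haar measure. Hilbert's irreducibility theorem survives in the maximal Galois extension $\bar K[\bfsig]$ of $K$ inside $\bar K(\bfsig)$, by Jarden \cite{Jarden}, and in $L\cap\bar K[\bfsig]$ for any given Galois extension $L/K$, by Bary-Soroker and Fehm \cite{BF}. It fails in $\bar K(\bfsig)$ itself. That field is pseudo algebraically closed and its absolute Galois group is free of rank $e$ \cite[Theorems 18.5.6 and 18.6.1]{FJ}, so at first sight little arithmetic is left in it.

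Nevertheless, $\bar K(\bfsig)$ has been studied as a candidate base field for anabelian geometry. For $e\geq2$, Jarden and Petersen \cite{JP} proved the injectivity part of the section conjecture over it, and Asayama \cite{Asayama} showed that it is Kummer-faithful when $K$ is a number field. Over Kummer-faithful fields one can reconstruct function fields of one variable \cite[Theorem 1.11]{MochizukiIII}. One can also treat those isomorphisms of fundamental groups of affine curves that are assumed to preserve the decomposition groups of points \cite{Hoshi}. To our knowledge, (G1) was open over $\bar K(\bfsig)$, even for isomorphisms of curves. We prove the whole conjecture.

\begin{theorem}\label{thm:main}
Let $K$ be a finitely generated extension of $\QQ$ and let $e\geq2$. Then for almost all $\bfsig\in\Gal(K)^e$, Grothendieck's conjecture holds over $\bar K(\bfsig)$, and over every subfield of a finitely generated extension of $\bar K(\bfsig)$.
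\end{theorem}

In particular this applies to all the fields $L\cap\bar K[\bfsig]$ at once. For $e=1$ the statement is false, see the remark at the end.

Mochizuki's proof rests on $p$-adic Hodge theory and needs a discrete $p$-adic valuation on the base field. A pseudo algebraically closed field has no discrete valuation at all \cite[Corollary 11.5.5]{FJ}. We take a different route, through abelian varieties. For a prime $p$ write $T_pA$ for the Tate module of $A$ and $V_pA=T_pA\otimes\QQ_p$. We say that a field $M$ satisfies {\bf Condition~\ref{condT}} if Tate's conjecture holds over it in the following form.
\begin{equation}\label{condT}\tag{$\mathcal{T}_p$}
\begin{minipage}{11cm}
{\it Let $M'/M$ be finite, let $B$ be an abelian variety over $M'$, and let $A$ be an abelian variety over $M'$ or $A=\Gm$. Then every $\Gal(M')$-equivariant linear map $V_pA\to V_pB$ lies in $\Hom(A_{\bar M},B_{\bar M})\otimes\QQ_p$.}
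\end{minipage}
\end{equation}
For $A=\Gm$ this says that the map is zero.

\begin{theorem}\label{thm:tate}
Let $M$ be a field of characteristic zero that satisfies Condition~\ref{condT} for one prime $p$. Then Grothendieck's conjecture holds over $M$.
\end{theorem}

Grothendieck himself pointed out the resemblance between his conjecture and Tate's; see \cite[\S1]{NTM} for the distance between them. What bridges it here is a statement on pro-$p$ groups, Proposition~\ref{prop:group}: an epimorphism onto a surface group which is virtually equivariant on the homology of each finite cover is itself virtually equivariant. This reduces Theorem~\ref{thm:tate} to Mochizuki's theorem over finitely generated fields, which we use and do not reprove. A dimension count in reductive groups shows that almost all $\bar K(\bfsig)$ inherit Condition~\ref{condT} from $K$, and Theorem~\ref{thm:main} follows.

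\section{Tate's conjecture}
\noindent
We need two known results on abelian varieties.

\begin{proposition}[Faltings {\cite[Chapter VI]{Faltings}}]\label{prop:faltings}
Let $K$ be finitely generated over $\QQ$. Then $K$ satisfies Condition~\ref{condT}, and $V_pA$ is a semisimple representation of $\Gal(K)$ for every abelian variety $A$ over $K$.
\end{proposition}

The case $A=\Gm$ of the condition follows from Weil's theorem: a Frobenius element at a point of good reduction with residue field $\FF_q$, $p\nmid q$, acts on $V_p\Gm$ by $q$, while its eigenvalues on $V_pB$ have absolute value $q^{1/2}$.

\begin{proposition}[{\cite[Corollary 1.5]{Noot}}]\label{prop:noot}
Let $K$ be finitely generated over $\QQ$ and let $\mathcal A$ be an abelian scheme over a smooth $K$-variety $S$ with geometric generic point $\bar\eta$. Then there exists $s\in S(\bar K)$ such that the specialization map ${\rm End}(\mathcal A_{\bar\eta})\to{\rm End}(\mathcal A_s)$ is bijective.
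\end{proposition}

\begin{lemma}\label{lem:inherit}
If $M$ satisfies Condition~\ref{condT}, then so do all subfields and all finitely generated extensions of $M$.
\end{lemma}

\begin{proof}
The group $\Hom(A,B)$ does not change under an extension of algebraically closed fields. This gives the claim for subfields.

Now let $E/M$ be finitely generated, let $A$ and $B$ be defined over $E$, and let $u\colon V_pA\to V_pB$ be $\Gal(E)$-equivariant. The condition passes to finite extensions, so we may assume that $E$ is the function field of a smooth $M$-variety $S$ over which $B$ extends to an abelian scheme, and $A$ to an abelian scheme or to $\Gm$. These data descend to a finitely generated subfield of $M$. Proposition~\ref{prop:noot}, applied to $A\times B$, gives $s\in S(\bar M)$ with $\Hom(A_{\bar E},B_{\bar E})=\Hom(A_s,B_s)$; if $A=\Gm$, any $s$ has this property. As $u$ commutes with $\pi_1(S)$, its specialization at $s$ commutes with $\Gal(M(s))$. Hence $u\in\Hom(A_s,B_s)\otimes\QQ_p$.
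\end{proof}

\section{Random elements of reductive groups}
\noindent
Algebraic groups in this section need not be connected. The first lemma is well known, cf.~\cite[\S5.2]{Serre}.

\begin{lemma}\label{lem:null}
Let $G$ be a profinite group, $\bG$ a linear algebraic group over $\QQ_p$, and $\rho\colon G\to\bG(\QQ_p)$ a continuous homomorphism with Zariski dense image. If $Z\subseteq\bG$ is closed and $\dim Z<\dim\bG$, then $\rho^{-1}(Z)$ has Haar measure zero.
\end{lemma}

\begin{proof}
Take an irreducible counterexample $Z$ of least dimension. The preimages of the translates $\rho(g)Z$ all have the same positive measure. By minimality, the preimages of two distinct translates meet in a null set. So there are only finitely many translates. Their union is a proper closed subset of $\bG$ containing $\rho(G)$, a contradiction.
\end{proof}

The next lemma is a variant of the classical fact that almost every pair of elements generates a connected compact Lie group topologically.

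\begin{lemma}\label{lem:pairs}
Let $\bG$ be a reductive group over $\mathbb{C}$ and $W$ a representation of $\bG$ with $W^{\bG^0}=0$. Then the set $Z$ of pairs in $\bG^2$ with a common nonzero fixed vector is closed and contains no component of $\bG^2$.
\end{lemma}

\begin{proof}
The set $Z$ is closed because it is defined by the non-injectivity of $(g_1-1,g_2-1)\colon W\to W^2$. Let $U$ be a maximal compact subgroup of $\bG(\mathbb{C})$. It meets every component of $\bG$, and $U^0$ is Zariski dense in $\bG^0$. Since $U$ acts smoothly on a sphere in $W$, the stabilizers in $U$ of nonzero vectors fall into finitely many conjugacy classes \cite[Chapter IV]{Bredon}. Let $U_1,\dots,U_r$ represent them. From $W^{\bG^0}=0$ we get $\dim U_i<\dim U$. The set $Z\cap U^2$ is covered by the images of the smooth maps
\[
U\times^{U_i}U_i^2\to U^2,\qquad [u,(a,b)]\mapsto(uau^{-1},ubu^{-1}),
\]
whose sources have dimension $\dim U+\dim U_i<2\dim U$. So $Z\cap U^2$ is a null set in $U^2$, whereas each component of $\bG^2$ meets $U^2$ in a nonempty open set.
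\end{proof}

\begin{proposition}\label{prop:random}
Let $W$ be a finite dimensional continuous semisimple representation of a profinite group $G$ over $\QQ_p$, and let $e\geq2$. Then for almost all $\bfsig\in G^e$, every vector of $W$ with finite $\langle\bfsig\rangle$-orbit has finite $G$-orbit.
\end{proposition}

\begin{proof}
We may assume that $e=2$. The Zariski closure $\bG$ of the image of $G$ is reductive. So for each $r\geq1$ there is a decomposition of representations $\Sym^rW=(\Sym^rW)^{\bG^0}\oplus W_r$. Embed $\QQ_p$ into $\mathbb{C}$ and apply Lemma~\ref{lem:pairs} to $W_r$, and then Lemma~\ref{lem:null} to $G^2\to\bG^2(\QQ_p)$. It follows that almost all $\bfsig$ fix no nonzero vector in any $W_r$.

Take such a $\bfsig$ and a finite orbit $\{w_1,\dots,w_n\}$ of $\langle\bfsig\rangle$. The coefficients of $\prod_i(t-w_i)\in(\Sym W)[t]$ are fixed by $\bfsig$, hence by $\bG^0$. Therefore the preimage of $\bG^0$, which is open in $G$, permutes the roots $w_1,\dots,w_n$.
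\end{proof}

\section{Pro-$p$ surface groups}\label{sec:groups}
\noindent
For a pro-$p$ group $\Gamma$ we denote by $\Gamma=\Gamma_1\geq\Gamma_2\geq\cdots$ its closed lower central series. Throughout this section $\Delta$ is a {\bf surface group}, by which we mean the pro-$p$ completion of the fundamental group of a closed orientable surface of genus $g\geq2$. Open subgroups of $\Delta$ are again surface groups.

Put $\lie_j=\Delta_j/\Delta_{j+1}$ for $j\geq 1$ and $\lie_0=0$. By Labute \cite{Labute}, each $\lie_j$ is a free $\ZZ_p$-module, and $\bigoplus_j\lie_j$ is the Lie algebra over $\ZZ_p$ with generators $a_1,b_1,\dots,a_g,b_g$ and the single relation $\omega=\sum_i[a_i,b_i]$. The following consequence is standard.

\begin{lemma}\label{lem:center}
Let $j\geq1$. The map $\ad\colon\lie_j\to\Hom(\lie_1,\lie_{j+1})$ is injective with torsion-free cokernel. If $\delta\in\Delta$ commutes with an open subgroup of $\Delta$ modulo $\Delta_{j+1}$, then $\delta\in\Delta_j$. In particular, $\Delta$ has trivial center.
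\end{lemma}

\begin{proof}
For the first claim we show that $\ad$ is injective modulo $p$. The Lie algebra $\bigoplus\lie_j/p$ embeds into its enveloping algebra $\FF_p\langle a_1,\dots,b_g\rangle/(\omega)$, which has as a basis the words that do not contain $b_ga_g$. Since $g\geq2$, this set of words is stable under multiplication by $a_1$ and $b_1$ on either side. So a combination of such words of length $j$ that commutes with $a_1$ and $b_1$ does so already in the free algebra. It is then a scalar multiple of both $a_1^j$ and $b_1^j$, hence zero.

If $\delta$ is as stated and lies in $\Delta_i\smallsetminus\Delta_{i+1}$ with $i<j$, then $\ad(\delta)\colon\lie_1\to\lie_{i+1}$ vanishes on an open subgroup. So it is zero, against the first claim.
\end{proof}

Let $\Gamma$ be a finitely generated pro-$p$ group and $\alpha\colon\Gamma\to\Delta$ an epimorphism. A pair $\phi=(\phi_\Gamma,\phi_\Delta)\in\Aut(\Gamma)\times\Aut(\Delta)$ transforms $\alpha$ into ${}^\phi\alpha=\phi_\Delta\circ\alpha\circ\phi_\Gamma^{-1}$. We call $\phi$ {\bf neat} if it acts trivially on $\Gamma^\ab/p^2$ and on $\Delta^\ab/p^2$. The {\bf depth} of $\phi$ is the supremum of all $j\geq0$ such that ${}^\phi\alpha$ and $\alpha$ are $\Delta$-conjugate modulo $\Delta_{j+1}$. Thus the depth is positive if and only if $\phi$ commutes with $\alpha^\ab$. By compactness, it is infinite if and only if ${}^\phi\alpha$ is conjugate to $\alpha$.

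We measure the depth by a Johnson homomorphism, cf.~\cite{Johnson}. Let
\[
\cH_j=\Hom(\Gamma,\lie_{j+1}),\qquad
\cI_j=\{x\mapsto[z,\alpha(x)]\mid z\in\lie_j\}\subseteq\cH_j .
\]
By Lemma~\ref{lem:center} and the surjectivity of $\alpha$, the finitely generated $\ZZ_p$-module $\cH_j/\cI_j$ is torsion-free. Suppose that
\begin{equation}\label{eq:normal}
{}^\phi\alpha\equiv\alpha \mod \Delta_{j+1}.
\end{equation}
Then $\tau(\phi)\colon x\mapsto{}^\phi\alpha(x)\,\alpha(x)^{-1}$ defines an element of $\cH_j$. The natural action of $\phi$ on $\cH_j$ preserves $\cI_j$, and
\begin{equation}\label{eq:cocycle}
\tau(\phi^n)=(1+\phi+\dots+\phi^{n-1})\,\tau(\phi).
\end{equation}
Moreover, $\phi$ has depth greater than $j$ if and only if $\tau(\phi)\in\cI_j$. This is clear for $j=0$. For $j\geq1$, an element that conjugates $\alpha$ to ${}^\phi\alpha$ modulo $\Delta_{j+2}$ is central modulo $\Delta_{j+1}$, so it lies in $\Delta_j$.

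\begin{lemma}\label{lem:log}
Let $\phi$ be neat. Then all positive powers of $\phi$ have the same depth. If this depth is $j<\infty$ and \eqref{eq:normal} holds, then $p^{-m}\tau(\phi^{p^m})$ converges for $m\to\infty$ to an element $\tau_\infty\in\cH_j\smallsetminus\cI_j$.
\end{lemma}

\begin{proof}
If $\phi$ has infinite depth, then so do its powers. Let the depth be $j<\infty$. Composing $\phi_\Delta$ with an inner automorphism affects neither neatness nor the depth of any power, so we may assume \eqref{eq:normal}. By \eqref{eq:cocycle} we have $\tau(\phi^n)=n\,u_n\tau(\phi)$, where
\[
u_n=\sum_{r\geq1}\binom{n-1}{r-1}\frac{(\phi-1)^{r-1}}{r}.
\]
Since $\phi$ is neat, $\phi\equiv1\bmod p^2$ on $\cH_j$. Hence the operators $(\phi-1)^{r-1}/r$ with $r\geq2$ are divisible by $p$ and tend to zero. So $u_n\equiv1\bmod p$, and $u_{p^m}$ converges to an operator $u\equiv1\bmod p$. All these operators induce automorphisms of the torsion-free module $\cH_j/\cI_j$, in which $\tau(\phi)\neq0$. Thus neither $\tau(\phi^n)$ nor $\tau_\infty=u\tau(\phi)$ lies in $\cI_j$.
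\end{proof}

On an abelian cover of exponent $p^k$, a power of $\phi$ of size $O(p^k)$ is already neat. The proof of Proposition~\ref{prop:group} depends on this bound being linear in $p^k$.

\begin{lemma}\label{lem:neat}
Let $\Gamma$ be a pro-$p$ group with $d$ generators, let $\phi\in\Aut(\Gamma)$ act trivially on $\Gamma^\ab/p$, and let $N\geq\Gamma^{p^k}\Gamma_2$ be an open subgroup. If $p^m\geq dp^k$, then $\phi^{p^{m+1}}$ preserves $N$ and acts trivially on $N^\ab/p^2$.
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $R=\FF_p[[\Gamma]]$ and let $J$ be the kernel of $R\to\FF_p[\Gamma/N]$. The ring $R/J$ is commutative, and the image of $I$ in it is generated by $d$ elements whose $p^k$-th powers vanish. So $I^{dp^k}\subseteq J$. Since $\phi$ is trivial on $I/I^2$, we have $(\phi-1)I^a\subseteq I^{a+1}$ for all $a$. Hence for $x\in N$,
\[
\phi^{p^m}(x)-x=(\phi-1)^{p^m}(x-1)\in I^{p^m+1}\subseteq JI .
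\]
In particular $\phi^{p^m}(x)\in N$. If $I_N$ is the augmentation ideal of $\FF_p[[N]]$, then $J=I_N\otimes_{\FF_p[[N]]}R$. So $x\mapsto x-1$ induces an isomorphism $N^\ab/p\cong I_N/I_N^2\cong J/JI$. Thus $\phi^{p^m}$ is trivial on $N^\ab/p$, and its $p$-th power is trivial on $N^\ab/p^2$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $a\colon V'\to V$ be a surjection of finite dimensional $\QQ_p$-vector spaces with $\dim V\geq4$. Let $\omega\in\bigwedge^2V$ be nondegenerate and let $t\colon V'\to\bigwedge^2V/\langle\omega\rangle$ be linear. Assume that $(\xi\wedge\eta)(t(x))=0$ whenever $\xi,\eta\in V^*$ vanish at $a(x)$ and $(\xi\wedge\eta)(\omega)=0$. Then there exists $z\in V$ such that $t(x)=z\wedge a(x)$ for all $x$.
\end{lemma}

\begin{proof}
Fix $x$, put $v=a(x)$, and lift $t(x)$ to $\theta\in\bigwedge^2V$. View $\theta$ and $\omega$ as bilinear forms on $v^\perp\subseteq V^*$. By assumption $\theta(\xi,\cdot)$ is a multiple of $\omega(\xi,\cdot)$ for each $\xi\in v^\perp$. By linearity in $\xi$, a single factor $c$ works for all $\xi$. Then $\theta-c\omega$ vanishes on $v^\perp$, so it lies in $V\wedge v$. Hence $t(x)\in V\wedge a(x)$ modulo $\omega$. In particular $t$ factors through $a$, and we may assume that $a$ is the identity.

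Let $\cO(-1)\subseteq V\otimes\cO$ be the tautological bundle on the space of lines in $V$, and let $Q$ be the quotient bundle. Since $\omega$ is not decomposable over any field extension, the wedge product makes $Q\otimes\cO(-1)$ a subbundle of $(\bigwedge^2V/\langle\omega\rangle)\otimes\cO$. We have shown that $t$ maps $\cO(-1)$ into this subbundle at all rational points, and these are Zariski dense. So $t$ is given by a global section of $Q$. As $H^1(\cO(-1))=0$, this section comes from some $z\in V$.
\end{proof}

\begin{proposition}\label{prop:group}
Let $\alpha\colon\Gamma\to\Delta$ be an epimorphism from a finitely generated pro-$p$ group onto a surface group, and let $\phi$ be a neat pair. Assume that for every open subgroup $N\leq\Delta$, some positive power of $\phi$ preserves $N$ and $N'=\alpha^{-1}(N)$ and commutes with the map $(N')^\ab\to N^\ab$ induced by $\alpha$. Then ${}^\phi\alpha$ is $\Delta$-conjugate to $\alpha$.
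\end{proposition}

\begin{proof}
Let $N\leq\Delta$ be open. Every sufficiently divisible power of $\phi$ restricts to a neat pair for $\alpha\colon N'\to N$. By Lemma~\ref{lem:log}, all positive powers that restrict to a neat pair have the same depth $d_N$ there. By assumption $d_N\geq1$. We must show that $d_\Delta=\infty$.

Suppose not, and choose $N$ such that $j=d_N$ is minimal. Replacing $\Gamma$, $\Delta$ and $\phi$ by $N'$, $N$ and a power of $\phi$, we obtain
\[
1\leq j=d_\Delta<\infty,\qquad d_N\geq j\ \mbox{ for all open } N\leq\Delta .
\]
Next we compose $\phi_\Delta$ with conjugation by a suitable $\gamma\in\Delta$ to achieve \eqref{eq:normal}. This changes no $d_N$. Indeed, in the profinite group $\Delta\rtimes\Aut(\Delta)$ we have $(\gamma\phi_\Delta)^n=\gamma_n\phi_\Delta^n$, with $\gamma_n\in N$ for all sufficiently divisible $n$. Let $\tau_\infty\notin\cI_j$ be given by Lemma~\ref{lem:log}. We will show that $\tau_\infty\in\cI_j$.

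Fix $c$ such that $\Gamma$ is generated by $p^{c-1}$ elements, and put $\psi_k=\phi^{p^{k+c}}$, so that
\begin{equation}\label{eq:limit}
\tau_\infty=\lim_{k\to\infty}p^{-k-c}\tau(\psi_k).
\end{equation}
Let $N\geq\Delta^{p^k}\Delta_2$ be open. By Lemma~\ref{lem:neat}, applied to both $\Gamma$ and $\Delta$, the pair $\psi_k$ restricts to a neat pair for $N'\to N$. Its depth there is $d_N\geq j$. So there exists $\delta\in N$ with
\begin{equation}\label{eq:cover}
{}^{\psi_k}\alpha(x)\equiv\delta\,\alpha(x)\,\delta^{-1}\mod N_{j+1}\qquad\mbox{for all }x\in N'.
\end{equation}

{\it Case $j\geq2$.} Take $N=\Delta^{p^k}\Delta_2$. By \eqref{eq:normal} and \eqref{eq:cover}, $\delta$ commutes with $N$ modulo $\Delta_{j+1}$, so $\delta\in\Delta_j$ by Lemma~\ref{lem:center}. The image of $N$ in $\lie_1$ is $p^k\lie_1$, hence the image of $N_{j+1}$ in $\lie_{j+1}$ is $p^{k(j+1)}\lie_{j+1}$. For any $x\in\Gamma$ we apply \eqref{eq:cover} to $x^{p^k}$ and get
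\[
p^k\bigl(\tau(\psi_k)(x)-[\delta,\alpha(x)]\bigr)\in p^{k(j+1)}\lie_{j+1}.
\]
Thus the class of $\tau(\psi_k)$ in $\cH_j/\cI_j$ is divisible by $p^{kj}$. Since this module is torsion-free and $j\geq2$, \eqref{eq:limit} gives $\tau_\infty\in\cI_j$.

{\it Case $j=1$.} Here $\lie_2=\bigwedge^2\lie_1/\langle\omega\rangle$. Let $x\in\Gamma$, and let $\xi,\eta\in\Hom(\lie_1,\ZZ_p)$ vanish at $\alpha(x)$ and satisfy $(\xi\wedge\eta)(\omega)=0$. Then $\xi\wedge\eta$ is a linear form on $\lie_2$. Take
\[
N=\{y\in\Delta\mid\xi(y),\eta(y)\in p^k\ZZ_p\}.
\]
Then $x\in N'$, and \eqref{eq:cover} says that ${}^{\psi_k}\alpha(x)\,\alpha(x)^{-1}\in N_2$. The form $\xi\wedge\eta$ maps $N_2$ into $p^{2k}\ZZ_p$. So $(\xi\wedge\eta)(\tau(\psi_k)(x))\in p^{2k}\ZZ_p$ for all $k$, and \eqref{eq:limit} gives $(\xi\wedge\eta)(\tau_\infty(x))=0$. Lemma~\ref{lem:linear}, applied to $\Gamma^\ab\otimes\QQ_p\to\lie_1\otimes\QQ_p$, now shows that $\tau_\infty\in\cI_1\otimes\QQ_p$. As $\cH_1/\cI_1$ is torsion-free, $\tau_\infty\in\cI_1$.

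In both cases we have reached a contradiction.
\end{proof}

\begin{remark}
Taking for $\alpha$ and $\phi_\Gamma$ the identity, we see that an outer automorphism of $\Delta$ of infinite order acts with infinite order on the homology of some open subgroup. For mapping classes of punctured surfaces, the corresponding statement is a theorem of Hadari \cite{Hadari}, proved by other means.
\end{remark}

\section{Function fields}
\noindent
For a variety $X$ over $K$, let $\Pi_X$ be the extension of $\Gal(K)$ obtained from $\pi_1(X)$ by replacing $\pi_1(X_{\bar K})$ with its maximal pro-$p$ quotient $\pi_1(X_{\bar K})^{(p)}$. We use Mochizuki's theorem in its pro-$p$ form.

\begin{proposition}[{\cite[Theorem A]{Mochizuki}}]\label{prop:mochizuki}
Let $K$ be finitely generated over $\QQ$, let $X$ be a smooth variety and $C$ a hyperbolic curve over $K$. Then every open homomorphism $\Pi_X\to\Pi_C$ over $\Gal(K)$ is induced, up to conjugation by $\pi_1(C_{\bar K})^{(p)}$, by a dominant morphism $X\to C$.
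\end{proposition}

In the rest of this section $k$ is an algebraically closed field. For a finitely generated extension $E/k$ let $A_E$ be the Albanese variety of a smooth projective model $X$ of $E$. Then $T_pA_E$ is the maximal torsion-free abelian pro-$p$ quotient of $\pi_1(X)$. We obtain an epimorphism
\[
\kappa_E\colon\Gal(E)\to T_pA_E
\]
that kills the inertia groups of all valuations of $E/k$. For an abelian variety $B$ over $k$, we call a homomorphism $\Gal(E)\to T_pB$ {\bf algebraic} if it has the form $u\circ\kappa_E$ with $u\in\Hom(A_E,B)\otimes\QQ_p$. A $k$-embedding $\iota\colon F\to E$ induces a map $\iota^*\colon T_pA_E\to T_pA_F$.

\begin{lemma}\label{lem:unique}
If $F/k$ is a function field of one variable of genus at least $2$, then a $k$-embedding $\iota\colon F\to E$ is determined by $\iota^*$.
\end{lemma}

\begin{proof}
Embed the curve $C$ of $F$ into $A_F$. Two dominant morphisms $X\to C$ with the same effect on Tate modules differ by a translation of $A_F$ that preserves $C$. This translation acts trivially on the homology of $C$, so its Lefschetz number on $C$ is nonzero. It therefore has a fixed point, and is trivial.
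\end{proof}

Let $F/k$ be a function field of one variable. We call a Galois extension $\tilde F/F$ {\bf admissible} if it has a finite subextension of genus at least $2$ and contains the maximal unramified pro-$p$ extension of each of its finite subextensions $F'$. Then $\kappa_{F'}$ factors through $\Gal(\tilde F/F')$. The following criterion makes no reference to an arithmetic Galois action.

\begin{proposition}\label{prop:criterion}
Let $E/k$ be finitely generated, let $\tilde F/F$ be admissible, and let $\alpha\colon\Gal(E)\to\Gal(\tilde F/F)$ be an epimorphism. For a finite subextension $F'$ of $\tilde F/F$ let $E'$ be the fixed field of $\alpha^{-1}(\Gal(\tilde F/F'))$. Assume that
\[
\kappa_{F'}\circ\alpha\colon\Gal(E')\to T_pA_{F'}
\]
is algebraic for every $F'$. Then there is a unique $k$-embedding $\iota\colon\tilde F\to\bar E$ such that $g\circ\iota=\iota\circ\alpha(g)$ for all $g\in\Gal(E)$.
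\end{proposition}

\begin{proof}
Any such $\iota$ restricts to embeddings $\iota_{F'}\colon F'\to E'$ with
\begin{equation}\label{eq:star}
\iota_{F'}^*\circ\kappa_{E'}=\kappa_{F'}\circ\alpha\quad\mbox{on }\Gal(E').
\end{equation}
The fields $F'$ of genus at least $2$ exhaust $\tilde F$, so uniqueness follows from Lemma~\ref{lem:unique}.

We now construct an embedding $\iota_{F'}$ satisfying \eqref{eq:star} for each $F'$ of genus at least $2$. For this we may assume that $F'=F$. Let $X$ and $C$ be smooth projective models of $E$ and $F$, and put $\Gamma=\pi_1(X)^{(p)}$ and $\Delta=\pi_1(C)^{(p)}$. Then $\Gamma$ is finitely generated, $\Delta$ is a surface group, and $\alpha$ induces an epimorphism $\beta\colon\Gal(E)\to\Delta$. Each open subgroup $N\leq\Delta$ corresponds to a finite subextension $F'$ of $\tilde F/F$ with $N^\ab=T_pA_{F'}$.

Let $g$ lie in an inertia group of a prime divisor of $X$, and suppose that $\beta(g)\neq1$. Choose an open normal subgroup $U$ of $\Delta$ not containing $\beta(g)$, and put $N=\langle\beta(g)\rangle U$. Then $\beta(g)$ is nontrivial in $N^\ab$, so $\kappa_{F'}(\alpha(g))\neq0$ for the corresponding field $F'$. But $\kappa_{E'}(g)=0$, which contradicts the assumption. So $\beta(g)=1$, and by purity of the branch locus $\beta$ factors through an epimorphism $\beta\colon\Gamma\to\Delta$.

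Choose a finitely generated subfield $K\subseteq k$ over which $X$ and $C$ are defined and have rational points. Fundamental groups and homomorphisms of abelian varieties are the same over $\bar K$ and over $k$. The rational points give decompositions $\Pi_X=\Gamma\rtimes\Gal(K)$ and $\Pi_C=\Delta\rtimes\Gal(K)$. Thus each $\phi\in\Gal(K)$ defines a pair in the sense of Section~\ref{sec:groups}, and after a finite extension of $K$ all these pairs are neat.

Let $N\leq\Delta$ be open and $N'=\beta^{-1}(N)$. Both groups are stable under an open subgroup of $\Gal(K)$, so the corresponding covers of $X$ and $C$ descend to a finite extension of $K$. By assumption, $(N')^\ab\to N^\ab$ is the canonical map $(N')^\ab\to T_pA_{E'}$ followed by a linear combination of finitely many homomorphisms $A_{E'}\to A_{F'}$. These are defined over a finite extension of $K$. Hence $(N')^\ab\to N^\ab$ commutes with an open subgroup of $\Gal(K)$. By Proposition~\ref{prop:group}, ${}^\phi\beta$ is conjugate to $\beta$ for every $\phi\in\Gal(K)$.

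Consequently the closed subgroup
\[
\bigl\{(x,y)\in\Pi_X\times_{\Gal(K)}\Pi_C\mid\beta(x\gamma x^{-1})=y\beta(\gamma)y^{-1}\mbox{ for all }\gamma\in\Gamma\bigr\}
\]
projects onto $\Pi_X$. The projection is injective since $\Delta$ has trivial center. So this subgroup is the graph of an epimorphism $\Pi_X\to\Pi_C$ over $\Gal(K)$ that extends $\beta$. By Proposition~\ref{prop:mochizuki}, $\beta$ is induced, up to conjugation, by a dominant morphism $X\to C$. This gives the required embedding.

It remains to glue. Let $F'\subseteq F''$ be finite Galois subextensions of $\tilde F/F$ of genus at least $2$. For $g\in\Gal(E)$, the embedding $g\circ\iota_{F''}\circ\alpha(g)^{-1}$ also satisfies \eqref{eq:star} for $F''$, so it equals $\iota_{F''}$ by Lemma~\ref{lem:unique}. In particular $\iota_{F''}(F')\subseteq E'$. The restriction of $\iota_{F''}$ to $F'$ satisfies \eqref{eq:star} on the open subgroup $\Gal(E'')$, hence on all of $\Gal(E')$, because $T_pA_{F'}$ is torsion-free. So it equals $\iota_{F'}$. The union of these embeddings is $\iota$.
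\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:tate}}

\begin{lemma}\label{lem:main}
Let $M$ satisfy Condition~\ref{condT}, and let $E$ and $F$ be finitely generated regular extensions of $M$, with $F$ of transcendence degree one. Let $\tilde F\supseteq F\bar M$ be a Galois extension of $F$ which is admissible over $F\bar M$. Then for every open homomorphism $\theta\colon\Gal(E)\to\Gal(\tilde F/F)$ over $\Gal(M)$ there is a unique $\bar M$-embedding $\iota\colon\tilde F\to\bar E$ such that
\begin{equation}\label{eq:equiv}
g\circ\iota=\iota\circ\theta(g)\quad\mbox{for all }g\in\Gal(E).
\end{equation}
\end{lemma}

\begin{proof}
The fixed field of the image of $\theta$ is finite over $F$ and regular over $M$. Replacing $F$ by it, we may assume that $\theta$ is surjective. Then $\theta$ restricts to an epimorphism $\alpha\colon\Gal(E\bar M)\to\Gal(\tilde F/F\bar M)$. We check the assumption of Proposition~\ref{prop:criterion}, with $k=\bar M$.

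A finite subextension of $\tilde F/F\bar M$ has the form $F'\bar M$ with $F'/F$ finite. Let $E'$ be the fixed field of $\theta^{-1}(\Gal(\tilde F/F'))$. Both $E'$ and $F'$ are regular over $M'=F'\cap\bar M$. Let $B$ be the Jacobian of $F'/M'$, and let $X$ be a smooth projective model of $E'/M'$ with Albanese variety $A$. The homomorphism
\[
u=\kappa_{F'\bar M}\circ\alpha\colon\Gal(E'\bar M)\to T_pB
\]
satisfies $u(gxg^{-1})=g\,u(x)$ for all $g\in\Gal(E')$.

Let $I$ be an inertia group of a prime divisor of $X_{\bar M}$. The corresponding decomposition group in $\Gal(E')$ has open image in $\Gal(M')$ and acts on $I\cong\hat\ZZ$ through the cyclotomic character. So $u(I)=0$, by Condition~\ref{condT} for $\Gm$. By purity, $u$ factors through $\pi_1(X_{\bar M})$, hence through a $\Gal(M')$-equivariant map $T_pA\to T_pB$. By Condition~\ref{condT} for $A$, the homomorphism $u$ is algebraic.

Proposition~\ref{prop:criterion} now gives a unique $\bar M$-embedding $\iota$ for which \eqref{eq:equiv} holds on $\Gal(E\bar M)$. For arbitrary $g\in\Gal(E)$, the map $g\circ\iota\circ\theta(g)^{-1}$ is an $\bar M$-embedding with the same property, so it equals $\iota$.
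\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tate}]
We begin with (G1). Let $E$ and $F$ be the function fields of $X$ and $Y$, and let $\tilde E$ and $\tilde F$ be their maximal extensions unramified over $X$ and $Y$. Then $\pi_1(X)=\Gal(\tilde E/E)$ and $\pi_1(Y)=\Gal(\tilde F/F)$. Since $Y$ is hyperbolic, $\tilde F/F\bar M$ is admissible. A dominant morphism $X\to Y$ induces the class of $\theta\colon\pi_1(X)\to\pi_1(Y)$ if and only if the corresponding embedding $F\to E$ extends to an $\bar M$-embedding $\iota\colon\tilde F\to\tilde E$ satisfying \eqref{eq:equiv}. So injectivity follows from the uniqueness in Lemma~\ref{lem:main}.

For surjectivity, let $\theta$ be open and let $\iota$ be given by Lemma~\ref{lem:main}. By \eqref{eq:equiv} we have $\iota(\tilde F)\subseteq\tilde E$ and $\iota(F)\subseteq E$. We obtain a dominant rational map $f$ from $X$ to the smooth completion $\bar Y$ of $Y$, and must show that $f$ is a morphism into $Y$. This can be checked over $\bar M$.

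Let $Y'\to Y_{\bar M}$ be a connected finite \'etale Galois cover whose completion $\bar Y'$ has genus at least $2$. Since $\iota(\tilde F)\subseteq\tilde E$, the map $f$ lifts to a rational map $X'\to\bar Y'$ on a connected finite \'etale cover $X'$ of $X_{\bar M}$. This lift is a morphism, because $X'$ is smooth and $\bar Y'$ embeds into an abelian variety. By descent, $f$ is a morphism to $\bar Y$. Suppose that its image contains a point $y\notin Y$. Then $f^*y$ is a nonzero divisor whose multiplicities are divisible by the ramification index of $\bar Y'$ over $y$. As $Y$ is hyperbolic, these indices are unbounded when $Y'$ varies, a contradiction.

For (G2) it suffices, in the same way, to show that for every open $\theta\colon\Gal(E)\to\Gal(F)$ over $\Gal(M)$ there is a unique $\bar M$-embedding $\iota\colon\bar F\to\bar E$ satisfying \eqref{eq:equiv}. As in \cite{Mochizuki} we use induction on the transcendence degree of $F/M$, here for all $M$ that satisfy Condition~\ref{condT}. If the degree is zero, then $F=M$ and there is nothing to prove.

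Otherwise choose a subfield $F_1$ of $F$ that has transcendence degree one over $M$ and is algebraically closed in $F$. Lemma~\ref{lem:main}, applied to the composition of $\theta$ with $\Gal(F)\to\Gal(F_1)$, gives an embedding $\bar F_1\to\bar E$, which every $\iota$ has to extend. Identify $\bar F_1$ with its image. Then $F_1\subseteq E$, and $\theta$ commutes with restriction to $\bar F_1$. The field $M_1=E\cap\bar F_1$ is finitely generated over $M$, so it satisfies Condition~\ref{condT} by Lemma~\ref{lem:inherit}. Both $E$ and $FM_1$ are regular over $M_1$, and $\theta$ is an open homomorphism $\Gal(E)\to\Gal(FM_1)$ over $\Gal(M_1)$. The induction hypothesis now gives the existence and uniqueness of $\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a prime $p$. By Lemma~\ref{lem:inherit} and Theorem~\ref{thm:tate}, it is enough to show that $\bar K(\bfsig)$ satisfies Condition~\ref{condT} for almost all $\bfsig$.

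Consider the triples $(K',A,B)$, where $K'/K$ is finite, $B$ is an abelian variety over $K'$, and $A$ is an abelian variety over $K'$ or $\Gm$. Up to isomorphism there are countably many. To each of them we attach the representation
\[
W=\Ind_{\Gal(K')}^{\Gal(K)}\Hom(V_pA,V_pB).
\]
It is semisimple by Proposition~\ref{prop:faltings}, because in characteristic zero duals, tensor products and induction from subgroups of finite index preserve semisimplicity. Hence almost all $\bfsig\in\Gal(K)^e$ satisfy the conclusion of Proposition~\ref{prop:random} for all these $W$ simultaneously. Fix such a $\bfsig$.

Let $M'/\bar K(\bfsig)$ be finite, let $A$ and $B$ be as in Condition~\ref{condT}, and let $u\colon V_pA\to V_pB$ be $\Gal(M')$-equivariant. Then $A$ and $B$ descend to a finite extension $K'\subseteq M'$ of $K$, and we may view $u$ as a vector in the corresponding $W$. Since $\Gal(M')$ is open in $\langle\bfsig\rangle$, the $\langle\bfsig\rangle$-orbit of $u$ is finite. So its $\Gal(K)$-orbit is finite, which means that $u$ commutes with an open subgroup of $\Gal(K')$. By Proposition~\ref{prop:faltings}, $u\in\Hom(A_{\bar K},B_{\bar K})\otimes\QQ_p$.
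\end{proof}

\begin{remark}
The assumption $e\geq2$ is necessary. Let $e=1$, $M=\bar K(\sigma_1)$ and $Y=\mathbb{P}^1_M\smallsetminus\{0,1,\infty\}$. As $\Gal(M)$ is abelian, conjugation by a lift of $\sigma_1$ is an automorphism of $\pi_1(Y)$ over $\Gal(M)$. It acts on $\pi_1(Y_{\bar M})^\ab$ through the cyclotomic character of $\sigma_1$, which has infinite order for almost all $\sigma_1$. But the only dominant endomorphisms of $Y$ are its six automorphisms, so (G1) fails.
\end{remark}

\end{document}
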